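# Truly Supercritical Trade-offs for Sum-of-Squares and the Complexity of Low-Degree Proof Search

Claude

*Autonomous unpublished manuscript*

## Abstract

We construct 3-CNF formulas of size $N$ that sum-of-squares (SoS) refutes in degree 3, but for which every refutation of degree up to $N^{\Omega(1)}$ has a coefficient with $2^{N^{\Omega(1)}}$ bits. Coefficients $\pm1$ suffice in unrestricted degree, so this trade-off is truly supercritical, by an exponential margin. It separates monomial size from bit size on CNF formulas, for both SoS and polynomial calculus, which Hakoniemi (2021) left open.

We also characterize the complexity of low-degree proof search on 3-CNF formulas. Degree-$d$ SoS refutability is decidable in time $N^{O(d)}$ if and only if exact semidefinite feasibility is in P. For polynomial calculus over $\mathbb Q$, the same holds with polynomial identity testing in place of semidefinite feasibility. All these results follow from a simulation of real quadratic equations by 3-CNF formulas. Separately, we give an unconditional supercritical size-depth trade-off for non-monotone arithmetic circuits computing Boolean functions.

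## 1 Introduction

A trade-off between two resources is *supercritical* if restricting one of them pushes the other above the value that suffices for every instance [BBI16, Raz16]. De Rezende, Fleming, Janett, Nordström and Pang [dRFJNP24] call it *truly* supercritical if this happens relative to the size of the input, and not only relative to its number of variables. They obtained such trade-offs for resolution, cutting planes and monotone circuits, concurrently with Göös, Maystre, Risse and Sokolov [GMRS24].

We study the phenomenon in algebraic and semialgebraic proof systems, where it bears on a basic algorithmic claim. Sum-of-squares and polynomial calculus are commonly said to admit proof search in time $N^{O(d)}$ for degree $d$. In the Turing model, this claim depends on the numbers in low-degree proofs being short. We show that it can fail already for 3-SAT.

### 1.1 Supercritical Trade-offs for Sum-of-Squares

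O'Donnell [OD17] observed that a low-degree SoS proof may need coefficients of exponential length. Raghavendra and Weitz [RW17] gave an example over Boolean variables. Hakoniemi [Hak21] gave one in which proofs with few monomials exist, but proofs with few bits do not.

These examples use general polynomial constraints. In the last two, the constraints are equations between sums of many variables. The case of CNF formulas, which are the standard inputs of proof complexity, remained open [Hak21].

Every unsatisfiable CNF formula has an SoS refutation with coefficients $\pm1$, obtained by listing all assignments. Our first result shows how far a degree bound can push the coefficients beyond this.

**Theorem 1.1 (Degree-coefficient trade-offs).** *For all large $n$ there is a 3-CNF formula $F_n$ of size $O(n^9)$ with the following properties.*

1. *It has refutations of degree 3 in SoS and in polynomial calculus over $\mathbb Q$.*
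2. *Every SoS refutation of degree at most $n$ has a coefficient of absolute value at least $2^{2^{n-2}}$.*
3. *Every polynomial calculus refutation of degree at most $n$ has bit size $\Omega(2^n)$.*

For total size, the restriction on degree can be removed.

**Theorem 1.2 (Monomial size versus bit size).** *There are 6-CNF formulas of size $O(n^9)$ that have refutations of degree 6 with $n^{O(1)}$ monomials, both in SoS and in polynomial calculus over $\mathbb Q$, but for which every refutation in either system has bit size $2^{\Omega(n)}$.*

### 1.2 The Complexity of Low-Degree Proof Search

Theorem 1.1 rules out writing down a low-degree proof efficiently in binary. One could still hope to decide whether such a proof exists. We identify exactly how hard this is.

*Semidefinite feasibility* is the following problem: given symmetric integer matrices $A_i$ and integers $b_i$, is there a real matrix $Y\succeq0$ with $\langle A_i,Y\rangle=b_i$ for all $i$? It is at least as hard as comparing integers given by arithmetic circuits [TV08], and to our knowledge it is not known to be in NP.

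**Theorem 1.3 (Low-degree proof search).** *The following are equivalent, where $N$ denotes formula size and algorithms are deterministic Turing machines.*

1. *Semidefinite feasibility is in P.*
2. *Whether a 3-CNF formula has an SoS refutation of degree $d$ can be decided in time $N^{O(d)}$.*
3. *Some polynomial-time algorithm distinguishes 3-CNF formulas that have an SoS refutation of degree 3 from those that have none of degree at most $N^{1/5}$.*

*The same equivalence holds with polynomial calculus over $\mathbb Q$ in place of SoS, and identity testing for arithmetic circuits over $\mathbb Z$ in place of semidefinite feasibility.*

Thus the SoS hierarchy for 3-SAT is as hard to evaluate exactly as an arbitrary semidefinite program. For polynomial calculus over $\mathbb Q$, a deterministic $N^{O(d)}$-time algorithm would imply circuit lower bounds by [KI04].

### 1.3 Supercritical Trade-offs for Non-monotone Circuits

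The first open problem in [dRFJNP24] asks for supercritical trade-offs for non-monotone circuits. Repeated squaring, which drives Theorem 1.1, gives an unconditional answer for arithmetic circuits on Boolean inputs. Every $n$-variate Boolean function has such a circuit of depth $O(n)$.

**Theorem 1.4 (Arithmetic circuit trade-offs).** *For even $n$, every $f:\{0,1\}^n\to\{0,1\}$ has an arithmetic circuit over $\mathbb C$ of size $O(n2^{n/2})$. For almost every $f$, any such circuit of size $S$ and depth $D$ satisfies $S(n+D)=\Omega(2^n)$.*

Adding dummy variables gives, for every constant $c\ge1$, functions of $N$ variables with circuits of size $s=O(N^c\log N)$ for which size $s^{1.4}$ requires depth $N^{c/2}$. The upper bound uses complex constants, so we do not settle the question for Boolean circuits.

### 1.4 Techniques

Following [RW17, Hak21], we represent a real number by the Hamming weight of a Boolean string. This is possible because low-degree SoS cannot tell that a Hamming weight is an integer [Gri01]. The difficulty is to impose equations between Hamming weights using clauses. A counting circuit would expose the digits of the weights, which the lower bound needs to keep hidden.

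We instead write each equation as an equality between the sizes of two sets, and let the formula assert that there is a bijection between them. The equation then has a derivation of degree 3.

For the lower bound we need a "uniformly random bijection" between two sets whose common size is not an integer. Its moments are easy to write down, and our main technical step, the Matching Lemma, shows that they are positive semidefinite. We express the moments through one element of an algebra that depends on a real parameter, and take the square root of this element inside the algebra.

### 1.5 Related Work

The closest work is [Hak21], whose combination of knapsack constraints and repeated squaring we keep. What is new here is the passage to CNF formulas and its extension to arbitrary quadratic systems. Sufficient conditions for short SoS coefficients appear in [RW17, BMV25]. The coefficient lower bounds for CNF formulas in [GHJ+22] concern Nullstellensatz and Sherali–Adams, and numbers of polynomial length.

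Our algebra is a variant of the partition algebra [Mar94, Jon94], and treating the size of a set as a real parameter is the idea behind Deligne's categories [Del07]. Potechin [Pot19] uses symmetry to prove SoS lower bounds in a related spirit.

Theorem 1.4 has analogues for circuits with sign gates or piecewise linear gates, which can also store many bits in one constant [TV97, VYS22].

### 1.6 Organisation of This Paper

Section 2 states the simulation theorem and derives Theorems 1.1–1.3 from it. Section 3 defines the formula, Section 4 proves the Matching Lemma, and Section 5 completes the proof of the simulation theorem. Section 6 proves Theorem 1.4, and Section 7 lists open problems.

## 2 Preliminaries and Proof Overview

We write $(t)_j=t(t-1)\cdots(t-j+1)$ for real $t$, with $(t)_0=1$. The *size* of a CNF formula is its number of literal occurrences.

### 2.1 Proof Systems and Pseudo-expectations

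A *term* is a product of literals, where $\bar x$ has value $1-x$. Polynomials are written as linear combinations of distinct terms, and $\|p\|$ is the sum of the absolute values of the coefficients of $p$. For a clause $C$, let $[C]$ be the term that equals 1 exactly when $C$ is false. Let $\mathrm{viol}_F=\sum_{C\in F}[C]$.

An *SoS refutation* of $F$ is an identity
$$-1=\sum_j\lambda_jg_j^2+\sum_{C\in F}p_C\,[C],\qquad \lambda_j>0,$$
with real coefficients that holds on the Boolean cube. Its *degree* is the maximum of the numbers $2\deg g_j$ and $\deg p_C+\deg[C]$.

A *polynomial calculus (PC) refutation* is a sequence of rational polynomials ending in 1. Each line is one of the following:

- a term $[C]$, or an axiom $x^2-x$ or $x+\bar x-1$;
- the product of an earlier line and a literal;
- a combination $\alpha p+\beta p'$ of two earlier lines.

Its *degree* is the largest degree of a line.

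In both systems, *monomial size* counts the terms written in the refutation. *Bit size*, defined for rational coefficients, also counts the binary length of all numbers, including the scalars $\alpha,\beta$.

A *$d$-pseudo-expectation* is a linear functional $\tilde E$ on the functions of degree at most $2d$ on the cube, such that $\tilde E[1]=1$ and $\tilde E[f^2]\ge0$ whenever $\deg f\le d$. The second item below is a quantitative form of an argument of Berkholz [Ber18].

**Lemma 2.1.** *Let $F$ be a 3-CNF formula, let $d\ge3$, and let $\tilde E$ be a $d$-pseudo-expectation with $\tilde E[\mathrm{viol}_F]\le\gamma$. Consider a refutation in which all terms of the $g_j$ and $p_C$, or of the lines, have degree at most $d-3$.*

1. *For SoS, $\gamma\sum_C\|p_C\|\ge1$.*
2. *For PC, $\sqrt\gamma\,\prod\max\{1,|\alpha|+|\beta|\}\ge1$, where the product is over all linear combination steps.*

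*In particular, there is no such refutation if $\gamma=0$.*

*Proof.* Let $h$ be a term of degree at most $d-3$. The functions $h[C]$ and $(1-h)[C]$ are 0/1-valued, so they equal their squares. Hence $0\le\tilde E[h[C]]\le\tilde E[[C]]\le\gamma$. Applying $\tilde E$ to the SoS identity gives item 1.

For item 2, use the seminorm $\tilde E[p^2]^{1/2}$. It is at most $\sqrt\gamma$ on the initial lines and equals 1 on the last line. Multiplication by a literal $\ell$ does not increase it, since $p^2=(\ell p)^2+(\bar\ell p)^2$ on the cube. The triangle inequality handles linear combinations. ∎

### 2.2 Simulating Real Equations by Clauses

A *quadratic system* is a list $Q=(q_1,\dots,q_r)$ of nonzero integer polynomials of degree at most 2 in real variables $y_1,\dots,y_\nu$. We read it as the equations $q_i=0$, and assume that every variable occurs.

**Theorem 2.2 (Simulation).** *Given $Q$ and $d\ge3$, one can construct in time $N^{O(1)}$ a 3-CNF formula $F=F(Q,d)$ of size $N=O(r^4d^4\sum_i\|q_i\|^2)$, and integer affine forms $T_1,\dots,T_\nu$ in its variables, with the following properties.*

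1. *Each $q_i(T_1,\dots,T_\nu)$ agrees on the cube with an integer linear combination of the terms $[C]$, $C\in F$.*
2. *Suppose that $a\in[-1,1]^\nu$ satisfies $q_1(a)=\dots=q_{r-1}(a)=0$ and $|q_r(a)|=\delta\le1$. Then there is a $d$-pseudo-expectation with $\tilde E[\mathrm{viol}_F]\le N^{O(d)}\delta$.*

Item 1 gives upper bounds in two ways.

**(U1)** If $-1$ is a linear combination of the $q_i$ plus a sum of squares of affine forms, then substituting $T$ for $y$ gives an SoS refutation of $F$ of degree 3.

**(U2)** PC derives each $q_i(T)$ in degree 3. From $T_i-\alpha$ and $T_j-\beta$ it also derives
$$T_iT_j-\alpha\beta=T_j(T_i-\alpha)+\alpha(T_j-\beta)$$
in degree 2. So whenever an equation expresses a new variable through variables with known rational values, PC derives the value of the new variable in degree 3.

### 2.3 Supercritical Trade-offs

*Proof of Theorem 1.1.* Let $Q$ consist of
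$$2y_0-1,\qquad y_i-y_{i-1}^2\quad(1\le i\le n),\qquad y_n,$$
in this order, and let $F_n=F(Q,n+3)$. Its size is $O(n^9)$. Put $a_i=2^{-2^i}$.

For the upper bounds, note that
$$y_i-a_i=(y_i-y_{i-1}^2)+(y_{i-1}-a_{i-1})^2+2a_{i-1}(y_{i-1}-a_{i-1}).$$
By induction, $y_n-a_n$ is a linear combination of the equations plus a sum of squares of affine forms. Subtract the last equation, divide by $a_n$, and apply (U1). In PC, (U2) gives $T_n-a_n$, and the last equation then gives a nonzero constant. Both refutations have $n^{O(1)}$ monomials.

For the lower bounds, the point $a$ satisfies all equations but the last, which it violates by $2^{-2^n}$. For large $n$, Theorem 2.2 therefore gives an $(n+3)$-pseudo-expectation with
$$\tilde E[\mathrm{viol}_{F_n}]\le 2^{-2^{n-1}}.\tag{2.1}$$
By Lemma 2.1, an SoS refutation of degree at most $n$ has $\sum_C\|p_C\|\ge2^{2^{n-1}}$. Its multipliers have only $n^{O(n)}$ coefficients, so one of them has absolute value at least $2^{2^{n-2}}$.

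In a PC refutation of bit size $B$, the product in Lemma 2.1 is $2^{O(B)}$. Hence $B=\Omega(2^n)$. ∎

*Proof of Theorem 1.2.* We use the standard XOR substitution and restriction (see [Ben09]). Replace every variable $z$ of $F_n$ by $z'\oplus z''$ and expand into a 6-CNF formula. Each $[C]$ becomes the sum of at most 8 new clause terms. Substituting $z'+z''-2z'z''$ for $z$ in the refutations above gives the upper bounds.

Now take any refutation of bit size $B<(4/3)^n$. Independently for each $z$, choose one of $z',z''$ at random and set it to a random bit. Rename the other variable to $z$ or $\bar z$, so that their XOR is $z$. Every clause term becomes 0 or a clause term of $F_n$.

A term that mentions $j$ of the pairs survives with probability at most $(3/4)^j$. So some restriction kills all terms mentioning more than $n$ pairs. It leaves a refutation of $F_n$ whose terms have degree at most $n$, and it increases neither $\sum_C\|p_C\|$ nor the PC scalars. Lemma 2.1 and (2.1) give $B=\Omega(2^n)$. Thus $B\ge(4/3)^n$ for large $n$. ∎

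### 2.4 Hardness of Proof Search

We first put semidefinite feasibility into a compact form. We use the bound of Porkolab and Khachiyan [PK97]: a feasible instance of encoding length $L$ has a solution with $1+\operatorname{tr}Y\le2^{2^n}$, where $n$ is a fixed polynomial in $L$.

**Lemma 2.3.** *Semidefinite feasibility reduces in polynomial time to deciding, for symmetric integer matrices $A_i$, whether there is an $X\succeq0$ with $\operatorname{tr}X=1$ and $\langle A_i,X\rangle=0$ for all $i$.*

*Proof.* Let $X$ be block diagonal, with a block $Y$, scalar blocks $\theta$ and $s$, and $2\times2$ blocks $B_1,\dots,B_n$. Write $\sigma=\operatorname{tr}Y+\theta$. Impose the homogeneous equations $\langle A_i,Y\rangle=b_i\theta$ from the given instance, together with
$$(B_j)_{11}=\sigma,\qquad 2(B_1)_{12}=\sigma,\qquad (B_{j+1})_{12}=(B_j)_{22},\qquad \theta=(B_n)_{22}+s.$$

Suppose the instance is feasible. Take a solution $Y$ as above, and put
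$$\theta=1,\qquad B_j=\sigma\begin{pmatrix}1&a_{j-1}\\a_{j-1}&a_j\end{pmatrix},\qquad s=1-\sigma a_n\ge0,$$
where $a_j=2^{-2^j}$. Then normalize the trace.

Conversely, let $X\succeq0$ be a nonzero solution. If $\sigma=0$, the equations force all blocks to vanish, so $\sigma>0$. Then $(B_j)_{12}>0$ and $(B_j)_{22}>0$ by induction on $j$. Hence $\theta>0$, and $Y/\theta$ solves the instance. ∎

*Proof of Theorem 1.3 for SoS.* The existence of a degree-$d$ refutation is a semidefinite feasibility instance of size $N^{O(d)}$. So item 1 implies item 2, which clearly implies item 3.

To show that item 3 implies item 1, take $h\times h$ matrices $A_i$ as in Lemma 2.3. Write $A_i=\sum_{j=0}^B2^jA_{ij}$, where the $A_{ij}$ are symmetric with entries in $\{0,\pm1\}$. Let $Q$ have as variables an $h\times h$ matrix $v$ and numbers $w_{i,1},\dots,w_{i,B}$. With the convention $w_{i,0}=w_{i,B+1}=0$, its equations are the nonzero polynomials among
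$$\operatorname{tr}(vv^{\mathsf T})-1,\qquad \langle A_{ij},vv^{\mathsf T}\rangle+h\,w_{i,j}-2h\,w_{i,j+1}\quad(0\le j\le B).$$
For fixed $i$, summing the latter with weights $2^j$ gives $\langle A_i,vv^{\mathsf T}\rangle$. The formula $F(Q,d)$ has size $N\le L^{O(1)}d^4$, so we can choose $d=L^{O(1)}$ with $d-3\ge N^{1/5}$.

Suppose a solution $X$ exists. Write $X=vv^{\mathsf T}$, and define $w_{i,1},\dots,w_{i,B}$ from the equations in turn. The equation for $j=B$ then holds because $\langle A_i,X\rangle=0$. Since $|\langle A_{ij},X\rangle|\le h$, all variables lie in $[-1,1]$. By Theorem 2.2 with $\delta=0$ and Lemma 2.1, there is no refutation of degree at most $d-3$.

Suppose no solution exists. Then the compact convex set $\{(\langle A_i,X\rangle)_i:X\succeq0,\ \operatorname{tr}X=1\}$ misses the origin. Separating it from the origin gives reals $\lambda_i$ with $\sum_i\lambda_iA_i\succeq I$. We have
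$$-1=\Big\langle\sum_i\lambda_iA_i-I,\;vv^{\mathsf T}\Big\rangle-\sum_i\lambda_i\langle A_i,vv^{\mathsf T}\rangle+\big(\operatorname{tr}(vv^{\mathsf T})-1\big).$$
The first summand is a sum of squares of linear forms, so (U1) gives a refutation of degree 3. ∎

*Proof of Theorem 1.3 for PC.* Identity testing is polynomial-time equivalent to deciding whether a circuit over $\{+,-,\times\}$ with the single input 1 evaluates to 0 [ABKM09].

The algorithm of [CEI96] decides degree-$d$ refutability with $N^{O(d)}$ field operations and zero tests. If each rational number is stored as a pair of circuits, the zero tests are instances of this problem. So item 1 implies item 2, and hence item 3.

Conversely, given a circuit, introduce variables $y_g,y'_g$ for every gate $g$, with the following equations:

- $y_g=y'_g=1$ at the input;
- $y_g=y_ey_f$ and $y'_g=y'_ey'_f$ if $g=e\times f$;
- $2y_g=y_ey'_f\pm y_fy'_e$ and $2y'_g=y'_ey'_f$ if $g=e\pm f$.

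These equations have a unique solution. By induction it lies in $[-1,1]$, it has $y'_g>0$, and $y_g/y'_g$ is the value of $g$. Add the equation $y_{\mathrm{out}}=0$ and choose $d$ as before.

If the circuit evaluates to 0, Theorem 2.2 and Lemma 2.1 exclude refutations of degree at most $d-3$. Otherwise (U2) gives a refutation of degree 3. ∎

Adding an equation $2y-1=0$ in a fresh variable makes all formulas in both reductions unsatisfiable, without affecting either proof.

## 3 The Formula

We now define $F(Q,d)$ and prove item 1 of Theorem 2.2. Let $k=24rd$. For each real variable $y_j$, take Boolean variables $x_{j,1},\dots,x_{j,2k}$, and put
$$S_j=\sum_{\ell=1}^{2k}x_{j,\ell},\qquad T_j=S_j-k.$$

Fix an equation $q$ of $Q$. Separating positive and negative coefficients, write
$$q(S_1-k,\dots,S_\nu-k)=P^+(S)-P^-(S),$$
where $P^+$ and $P^-$ are polynomials of degree at most 2 with nonnegative integer coefficients. Add $2d$ to both, so that their constant terms are at least $2d$. Multiplying out gives
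$$P^+(S)=\sum_{u\in U}\xi_u,\qquad P^-(S)=\sum_{w\in W}\eta_w.$$
Here each $\xi_u$ and $\eta_w$ is a product of at most two $x$-variables, and repetitions and empty products are allowed. The index sets $U$ and $W$ are initial segments of the positive integers, of size at most $9k^2\|q\|+2d$.

The clauses for $q$ say that $\{u:\xi_u=1\}$ is in bijection with $\{w:\eta_w=1\}$. For $u\in U$ and $w\in W$, take fresh variables $m_{u,w}$ for the bijection, and $b_{u,w},c_{u,w}$ for partial sums. With $b_{u,0}=c_{0,w}=0$, consider the equations
$$b_{u,w}=b_{u,w-1}+m_{u,w},\qquad c_{u,w}=c_{u-1,w}+m_{u,w},\tag{3.1}$$
$$b_{u,|W|}=\xi_u,\qquad c_{|U|,w}=\eta_w.\tag{3.2}$$
Each involves at most three variables. For every assignment to these variables that violates the equation, include the clause falsified exactly by that assignment.

The formula $F(Q,d)$ is the conjunction of these clauses over all $q$ in $Q$. Its size is $O(\sum_ik^4\|q_i\|^2)$, as claimed.

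*Proof of Theorem 2.2, item 1.* On the cube, the difference of the two sides of an equation in (3.1) or (3.2) is an integer linear combination of its clause terms. By telescoping, the same holds for $\xi_u-\sum_wm_{u,w}$ and for $\eta_w-\sum_um_{u,w}$. Finally,
$$q(T)=\sum_u\Big(\xi_u-\sum_wm_{u,w}\Big)-\sum_w\Big(\eta_w-\sum_um_{u,w}\Big).\qquad∎$$

## 4 The Matching Lemma

A uniformly random bijection between two sets of size $t$ contains a given partial matching of $j$ edges with probability $1/(t)_j$. This section shows that these moments remain positive semidefinite when $t$ is a real number.

### 4.1 Patterns

Fix $d$. A *tuple* over a finite set $U$ is a sequence of at most $d$ distinct elements, possibly empty. The *pattern* of a pair of tuples $(\mathbf u,\mathbf u')$ records their lengths and the set $\{(i,j):u_i=u'_j\}$.

Thus a pattern $\sigma$ consists of two lengths and a partial bijection between the positions, and there are at most $(d+1)^{d+2}$ patterns. Let $|\sigma|\le2d$ be the number of distinct elements in a pair with pattern $\sigma$. Let $\sigma^{\mathsf T}$ be the pattern of the reversed pair.

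For $X\subseteq U$, let $A_\sigma(X)$ be the 0/1 matrix indexed by tuples over $U$ whose $(\mathbf u,\mathbf u')$ entry is 1 exactly when the pair has pattern $\sigma$ and all its elements lie in $X$.

**Lemma 4.1.** *There are polynomials $\mu^\rho_{\sigma\sigma'}(s)$, each either zero or of the form $(s-|\rho|)_j$ with $j\le d$, such that for all $X\subseteq U$,*
$$A_\sigma(X)A_{\sigma'}(X)=\sum_\rho\mu^\rho_{\sigma\sigma'}(|X|)\,A_\rho(X).$$

*Proof.* Both sides vanish at $(\mathbf u,\mathbf u')$ unless both tuples lie in $X$. So let them lie in $X$ and have pattern $\rho$. We count the tuples $\mathbf v$ over $X$ such that $(\mathbf u,\mathbf v)$ has pattern $\sigma$ and $(\mathbf v,\mathbf u')$ has pattern $\sigma'$.

The positions of $\mathbf v$ matched by $\sigma$ or $\sigma'$ are forced. Whether the lengths and the forced entries meet all requirements depends only on $\sigma,\sigma',\rho$. If they do, the remaining $j$ positions can hold any distinct elements of $X$ outside $\mathbf u$ and $\mathbf u'$. This gives $(|X|-|\rho|)_j$ choices. ∎

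**Matching Lemma.** *For every real $t\ge2d$ there are reals $z_{\sigma\rho}$ and polynomials $\omega_{\sigma\rho}(s,s')$, of degree at most $d$ in each argument, with the following properties.*

1. *For all $X\subseteq U$ and $Y\subseteq W$, the matrix $Z(X,Y)=\sum_{\sigma,\rho}z_{\sigma\rho}\,A_\sigma(X)\otimes A_\rho(Y)$ satisfies*
$$Z(X,Y)^{\mathsf T}Z(X,Y)=\sum_{\sigma,\rho}\omega_{\sigma\rho}(|X|,|Y|)\,A_\sigma(X)\otimes A_\rho(Y).$$
2. *The value $\omega_{\sigma\rho}(t,t)$ is $1/(t)_{|\sigma|}$ if $\sigma=\rho$, and 0 otherwise.*
3. *If $|t'-t|\le1$, then $|\omega_{\sigma\rho}(t,t')-\omega_{\sigma\rho}(t,t)|\le t^{O(d)}|t'-t|$.*

### 4.2 Proof of the Matching Lemma

Let $\mathcal A$ be the real vector space with a basis $e_\sigma$ indexed by patterns. Define a product and a linear involution by
$$e_\sigma e_{\sigma'}=\sum_\rho\mu^\rho_{\sigma\sigma'}(t)\,e_\rho,\qquad e_\sigma^*=e_{\sigma^{\mathsf T}}.$$
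Define a linear functional $\tau$ by $\tau(e_\sigma)=(t)_j$ if $\sigma$ is the pattern of two equal tuples of length $j$, and $\tau(e_\sigma)=0$ otherwise.

**Lemma 4.2.** *The algebra $\mathcal A$ is associative and has a unit. It satisfies $(ab)^*=b^*a^*$, $\tau(ab)=\tau(ba)$ and $\tau(a^*)=\tau(a)$. Moreover, $\tau(e_\sigma^*e_\rho)$ is $(t)_{|\sigma|}$ if $\sigma=\rho$, and 0 otherwise.*

*Proof.* First let $t\ge2d$ be an integer and take $X=U$ of size $t$. The matrices $A_\sigma(X)$ are nonzero and have disjoint supports, so they are linearly independent. By Lemma 4.1, the map $e_\sigma\mapsto A_\sigma(X)$ identifies $\mathcal A$ with a matrix algebra, $*$ with transposition, and $\tau$ with the trace. The unit is the sum of the $e_\sigma$ over the patterns of two equal tuples, and $(t)_{|\sigma|}$ counts the pairs with pattern $\sigma$. So all the assertions hold.

On basis elements, each assertion is a polynomial identity in $t$. It holds for infinitely many $t$, and hence for all real $t$. ∎

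Since $t\ge2d$, we have $(t)_{|\sigma|}\ge1$ for every pattern. Therefore $\langle a,b\rangle=\tau(a^*b)$ is an inner product, with orthonormal basis $\hat e_\sigma=e_\sigma/\sqrt{(t)_{|\sigma|}}$.

Give $\mathcal A\otimes\mathcal A$ the induced product, involution and inner product. The adjoint of left multiplication by an element $g$ is left multiplication by $g^*$. Consider
$$\Omega=\sum_\sigma\hat e_\sigma\otimes\hat e_\sigma=\sum_\sigma\frac{e_\sigma\otimes e_\sigma}{(t)_{|\sigma|}},$$
which satisfies $\Omega^*=\Omega$.

**Lemma 4.3.** *Left multiplication by $\Omega$ is positive semidefinite.*

*Proof.* Let $g=\sum_ia_i\otimes b_i$. By Lemma 4.2, $\tau(a_i^*\hat e_\sigma a_j)=\langle a_ia_j^*,\hat e_\sigma\rangle$, and likewise for the $b_i$. Parseval's identity gives
$$\begin{aligned}
\langle g,\Omega g\rangle&=\sum_{i,j}\sum_\sigma\tau(a_i^*\hat e_\sigma a_j)\,\tau(b_i^*\hat e_\sigma b_j)=\sum_{i,j}\langle a_ia_j^*,\,b_ib_j^*\rangle\\
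&=\sum_{i,j}\tau(b_j^*a_j\,a_i^*b_i)=\Big\langle\sum_ja_j^*b_j,\ \sum_ia_i^*b_i\Big\rangle\ \ge\ 0.\qquad∎
\end{aligned}$$

*Proof of the Matching Lemma.* The square root of a positive semidefinite operator on a finite-dimensional space is a real polynomial in that operator. Evaluating this polynomial at $\Omega$ gives an element
$$Z=\sum_{\sigma,\rho}z_{\sigma\rho}\,e_\sigma\otimes e_\rho\qquad\text{with}\qquad Z^*=Z,\quad Z^2=\Omega.$$
Define
$$\omega_{\sigma\rho}(s,s')=\sum_{\sigma_1,\sigma_2,\rho_1,\rho_2}z_{\sigma_1\rho_1}z_{\sigma_2\rho_2}\,\mu^\sigma_{\sigma_1\sigma_2}(s)\,\mu^\rho_{\rho_1\rho_2}(s').$$
The matrix $Z(X,Y)$ is symmetric because $Z^*=Z$, so item 1 follows from Lemma 4.1. Item 2 is the equation $Z^2=\Omega$.

For item 3, observe that
$$\sum_{\sigma,\rho}z_{\sigma\rho}^2\le\langle Z,Z\rangle=(\tau\otimes\tau)(\Omega)=\sum_{j=0}^d(t)_j\le(d+1)t^d.$$
By Cauchy–Schwarz and the bound on the number of patterns, $\sum|z_{\sigma\rho}|\le t^{O(d)}$.

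Every nonzero $\mu(s)$ is a product of at most $d$ factors $s-j$ with $0\le j<3d$. For $|s-t|\le1$, each factor has absolute value at most $t+1$. Hence $|\mu(t)|\le(t+1)^d$ and $|\mu(t')-\mu(t)|\le d(t+1)^{d-1}|t'-t|$, which proves item 3. ∎

## 5 Construction of the Pseudo-expectation

We prove item 2 of Theorem 2.2. Fix $a$ and $\delta$ as in its statement, and put $\kappa_j=k+a_j$. A subscript $i$ marks the objects that Section 3 associates with $q_i$. Let
$$t_i=P_i^+(\kappa),\qquad t_i'=P_i^-(\kappa).$$
Then $2d\le t_i\le|U_i|\le N$ and $t_i-t_i'=q_i(a)$.

### 5.1 The Functionals

We start from Grigoriev's knapsack functional.

**Fact 5.1** ([Gri01]; see also [LPWY16]). *Let $D$ be an integer and $\kappa$ a real with $0\le D\le\kappa\le2k-D$. Define a linear functional on multilinear polynomials in $2k$ Boolean variables by $K_\kappa(\prod_{\ell\in I}x_\ell)=(\kappa)_{|I|}/(2k)_{|I|}$. Then $K_\kappa(g^2)\ge0$ whenever $\deg g\le D$, where $g^2$ is multilinearized.*

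A direct calculation on monomials shows that $K_\kappa((\sum_\ell x_\ell-\kappa)g)=0$ whenever $\deg g<2k$.

Let $E_0$ be the product of the functionals $K_{\kappa_j}$ over the $\nu$ strings. A Kronecker product of positive semidefinite matrices is positive semidefinite, so $E_0[g^2]\ge0$ whenever $\deg g\le k-1$.

We work with functions of $(x,M_1,\dots,M_r)$, where $x$ assigns the $x$-variables and $M_i$ is a partial matching between $U_i$ and $W_i$. Such a point determines an assignment to all variables of $F$. The $m$-variables indicate the matchings, and the $b$- and $c$-variables are given by (3.1). All these values are Boolean, so every polynomial in the variables of $F$ becomes a function of $(x,M_1,\dots,M_r)$.

For a partial matching $M$, write $m_M=\prod_{(u,w)\in M}m_{u,w}$. The products $x_I\,m_{M_1}\cdots m_{M_r}$ form a basis of our function space, since their evaluation matrix is triangular with respect to inclusion. We call them *basis monomials*. Such a monomial has *$x$-degree* $|I|$ and *matching degree* $\sum_i|M_i|$. The product of two basis monomials is a basis monomial or zero.

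Let $|f|$ be the sum of the absolute values of the coefficients of $f$ in this basis. Every variable of $F$ is a sum of at most $N$ basis monomials of degree one. So a multilinear polynomial $f$ of degree $e$ in these variables has $x$-degree and matching degree at most $e$, and $|f|\le N^e\|f\|$.

Let $\Phi_i$ be the linear map that replaces the factor $m_M$ of the $i$th matching, for $|M|\le2d$, by
$$\frac1{(t_i)_{|M|}}\prod_{(u,w)\in M}\xi_u\eta_w.$$
Define $E_i=E_{i-1}\circ\Phi_i$ on the functions of $(x,M_1,\dots,M_i)$ of matching degree at most $2d$.

The maps $\Phi_i$ commute with multiplication by functions of $x$, and together they raise the $x$-degree by at most $8d$. This gives two properties.

**(E1)** If $g$ is a basis monomial of $x$-degree less than $k-8d$, then $0\le E_i[g]\le1$.

**(E2)** If $H$ is a polynomial, and $\deg H$ plus the $x$-degree of $g$ is less than $k-8d$, then $E_i[H(S)g]=H(\kappa)E_i[g]$.

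### 5.2 Positivity

**Lemma 5.2.** *Let $f$ be a function of $(x,M_1,\dots,M_i)$ of matching degree at most $d$ and $x$-degree at most $d+8d(r-i)$. If $i<r$, then $E_i[f^2]\ge0$. If $i=r$, then $E_r[f^2]\ge-N^{O(d)}\delta\,|f|^2$.*

*Proof.* We use induction on $i$. The case $i=0$ holds because $d+8dr\le k-1$.

Let $i\ge1$. Choose one ordering of the edges of each partial matching between $U_i$ and $W_i$, and write
$$f=\sum_{\mathbf u,\mathbf w}\mathbf f_{\mathbf u,\mathbf w}\prod_jm_{u_j,w_j}.$$
Here $\mathbf f$ is a vector indexed by pairs of tuples, whose entries are functions of $(x,M_1,\dots,M_{i-1})$. The entries at unused pairs are zero. Let $X=\{u:\xi_u=1\}$ and $Y=\{w:\eta_w=1\}$. These sets depend on $x$, with $|X|=P_i^+(S)$ and $|Y|=P_i^-(S)$. Put
$$G_{\sigma\rho}=\mathbf f^{\mathsf T}\big(A_\sigma(X)\otimes A_\rho(Y)\big)\mathbf f.$$
An entry of $A_\sigma(X)\otimes A_\rho(Y)$ is zero or a monomial in $x$ of degree at most $8d$.

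The matchings $(\mathbf u,\mathbf w)$ and $(\mathbf u',\mathbf w')$ have a partial matching as their union exactly when $(\mathbf u,\mathbf u')$ and $(\mathbf w,\mathbf w')$ have the same pattern $\sigma$. In that case the union has $|\sigma|$ edges. Item 2 of the Matching Lemma with $t=t_i$ therefore gives
$$E_i[f^2]=\sum_\sigma\frac{E_{i-1}[G_{\sigma\sigma}]}{(t_i)_{|\sigma|}}=\sum_{\sigma,\rho}\omega_{\sigma\rho}(t_i,t_i)\,E_{i-1}[G_{\sigma\rho}].\tag{5.1}$$

The entries of the vector $Z(X,Y)\mathbf f$ have matching degree at most $d$ and $x$-degree at most $d+8d(r-i+1)$. The induction hypothesis applies to each of them. By item 1 of the Matching Lemma and (E2),
$$0\le E_{i-1}\big[\mathbf f^{\mathsf T}Z(X,Y)^{\mathsf T}Z(X,Y)\mathbf f\big]=\sum_{\sigma,\rho}\omega_{\sigma\rho}(t_i,t_i')\,E_{i-1}[G_{\sigma\rho}].\tag{5.2}$$
To check the degree condition in (E2), note that $\omega_{\sigma\rho}(P_i^+(S),P_i^-(S))$ has degree at most $4d$ in $S$. Also, $G_{\sigma\rho}$ has $x$-degree at most $10d+16d(r-1)$. The sum $16dr-2d$ is less than $k-8d$.

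If $i<r$, then $t_i'=t_i$, so (5.1) and (5.2) agree and the lemma follows.

If $i=r$, then $|t_r'-t_r|=\delta$. Each pair of basis monomials of $f$ contributes to just one $G_{\sigma\rho}$, so (E1) gives $\sum_{\sigma,\rho}|E_{r-1}[G_{\sigma\rho}]|\le|f|^2$. By item 3 of the Matching Lemma, (5.1) and (5.2) differ by at most $N^{O(d)}\delta\,|f|^2$. ∎

### 5.3 Proof of the Simulation Theorem

The clauses from (3.1) hold at every point $(x,M_1,\dots,M_r)$. For the equation $b_{u,|W_i|}=\xi_u$ in (3.2), the clause terms sum to the indicator that it fails, which is
$$\Big(\sum_wm_{u,w}-\xi_u\Big)^2=\xi_u+(1-2\xi_u)\sum_wm_{u,w}.$$
The map $\Phi_i$ sends this function to $\xi_u\,(1-P_i^-(S)/t_i)$. By (E2), its value under $E_r$ is $E_0[\xi_u]\,q_i(a)/t_i$.

Similarly, the clauses for $c_{|U_i|,w}=\eta_w$ contribute $E_0[\eta_w]\,(1-t_i/t_i)=0$. Summing over all equations gives
$$|E_r[\mathrm{viol}_F]|\le N\delta.$$

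It remains to correct the small failure of positivity. For multilinear $f$ of degree at most $d$ in the variables of $F$, Lemma 5.2 gives $E_r[f^2]\ge-N^{O(d)}\delta\,\|f\|^2$.

Let $\mathbb E$ be expectation under the uniform distribution on the cube. Expand $f$ in the orthonormal basis of products $\prod_{z\in I}(1-2z)$. At most $(N+1)^d$ products occur, each of norm at most $3^d$. Hence $\|f\|^2\le N^{O(d)}\,\mathbb E[f^2]$ by Cauchy–Schwarz.

So for a suitable $\varepsilon=N^{O(d)}\delta$, the functional
$$\tilde E=\frac{E_r+\varepsilon\,\mathbb E}{1+\varepsilon}$$
is a $d$-pseudo-expectation. It satisfies $\tilde E[\mathrm{viol}_F]\le N\delta+N\varepsilon\le N^{O(d)}\delta$. This completes the proof of Theorem 2.2. ∎

## 6 Trade-offs for Arithmetic Circuits

An arithmetic circuit over $\mathbb C$ has gates $+$ and $\times$ of fan-in 2, and leaves labelled by variables or complex constants. Its size is its number of nodes. It computes a Boolean function if it agrees with that function on all Boolean inputs.

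*Proof of Theorem 1.4.* Let $s=2^{n/2}$, and view the input as a pair $(i,j)$ with $0\le i,j<s$. Write $\zeta_\ell=\exp(2\pi\sqrt{-1}/2^\ell)$. For each $i$ we store the constant $\zeta_s^{e_i}$, where $e_i=\sum_jf(i,j)2^j$. A multiplexer with $O(s)$ gates selects the constant for the given $i$.

We recover the bits of the exponent by a recursive form of the Pohlig–Hellman method [PH78]. Suppose $\alpha=\zeta_\ell^e$, where $\ell$ is a power of two and $0\le e<2^\ell$. If $\ell=1$, then $e=(1-\alpha)/2$.

If $\ell=2h$, then $h$ squarings give $\alpha^{2^h}=\zeta_h^{e\bmod2^h}$. From this we recursively obtain the low bits $\beta_0,\dots,\beta_{h-1}$ of $e$. Then
$$\alpha\prod_{j<h}\big(1+\beta_j(\zeta_\ell^{-2^j}-1)\big)=\zeta_h^{\lfloor e/2^h\rfloor},$$
and a second recursive call gives the high bits. The procedure uses $O(\ell\log\ell)$ gates. A final multiplexer selects bit $j$, for a total size of $O(s\log s)$.

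For the lower bound we count circuits with $S\le2^n$. There are $2^{O(nS)}$ circuits if the values of the constants are left open. Fix one of depth $D$. Its outputs on the $2^n$ inputs are polynomials of degree at most $2^D$ in at most $S$ constants, and a Boolean function that it computes is determined by which of these polynomials vanish.

By [RBG01], $M$ polynomials of degree at most $\Delta$ in $S$ variables have at most $\binom{M\Delta+S}{S}$ zero patterns. So circuits of size $S$ and depth $D$ compute at most $2^{O(S(n+D))}$ Boolean functions. Sum over the at most $4^n$ pairs $(S,D)$ with $S(n+D)\le\varepsilon2^n$. For a small enough constant $\varepsilon>0$, this accounts for only $o(2^{2^n})$ functions. ∎

## 7 Concluding Remarks

**The range of the trade-off.** Theorem 1.1 holds up to degree $\Omega(N^{1/9})$. Can it be extended to linear degree? A first step would be a version of the Matching Lemma for sparse expander graphs.

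**Natural formulas.** Our formulas are designed to carry out real arithmetic. Do low-degree refutations of some familiar combinatorial principle also need superpolynomially long coefficients?

**Boolean circuits.** Theorem 1.4 relies on one constant holding many bits. The question of [dRFJNP24] about supercritical trade-offs for non-monotone Boolean circuits remains open.
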